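\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\llb{\mathopen{[\![}}
\def\rrb{\mathclose{]\!]}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}

\newtheorem*{thmblock}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{question}[subsubsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
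\numberwithin{equation}{subsection}

\begin{document}

\title[The number of non-archimedean charts]{The number of charts in non-archimedean Yomdin-Gromov parametrizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the number of maps needed in the non-archi\-me\-dean Yomdin-Gromov Lemma of Cluckers, Comte and Loeser. For $p$-adic varieties of dimension $m$ and degree $d>m$, and for a large order of approximation $r$, we show that in the worst case this number has the exact order $d^{m+1}r^m$. For all $r$ and all primes $p$, we bound it by $d^cr^m$ for semialgebraic subsets of $\ZZ_p^n$ of complexity $d$, with $c$ depending only on $n$. We also obtain the optimal bound $Cr^m$ for subanalytic families, and the bound $Cd^2r$ for curves over local fields of any characteristic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The lemma of Yomdin \cite{Yom} and Gromov \cite{Gro} writes a semialgebraic subset of the real unit cube as a finite union of images of maps with $C^r$-norm at most $1$. Pila and Wilkie \cite{PW} combined it with the determinant method of Bombieri and Pila \cite{BP}. In finer uses of that method, both $r$ and the degrees of the auxiliary varieties grow with the height, and one has to know how many maps are needed. Over the reals, Cluckers, Pila and Wilkie \cite{CPW} gave a bound polynomial in $r$ for subanalytic families. Binyamini and Novikov \cite{BN} gave the bound $Cr^m$ in dimension $m$, with $C$ polynomial in the degree for semialgebraic sets. For plane curves of degree $d$, the bound in \cite{BCN} is $d^2$ times a polynomial in $r$.

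A non-archimedean form of the lemma was proved by Cluckers, Comte and Loeser \cite[Theorem 3.2.3]{CCL}. Over a $p$-adic field it asserts that finitely many maps suffice, uniformly in a subanalytic family. The proof uses power maps of exponent divisible by $p^r$, so it produces exponentially many maps, and it does not follow the degree. Cluckers, Forey and Loeser \cite{CFL} reached $Cr^m$ maps when the residue characteristic exceeds a bound depending on the family. Their constant $C$ is not estimated, and their maps need not be definable.

In this paper we remove the condition on $p$, we make the constant polynomial in the degree, and we determine the exact order of magnitude in both parameters when $r$ is large.

\subsection{}\label{ssec:intro}
Let $K$ be a finite extension of $\QQ_p$, with valuation ring $\cO$. Following \cite{CCL}, a map $f:P\to\cO^n$ on an open set $P\subset\cO^m$ \emph{satisfies $T_r$} if it is $C^r$, its Taylor coefficients $\partial^\alpha f/\alpha!$ have norm at most $1$ for $|\alpha|\le r$, and
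$$
|f(u')-T^{<r}_{u,f}(u')|\le|u'-u|^r\quad\text{for all }u,u'\in P.
$$
Here $T^{<r}_{u,f}$ is the Taylor polynomial of degree $r-1$ at $u$, and $r\geq1$. We call such a map a \emph{chart}. A \emph{$T_r$-parametrization} of a set $X\subset\cO^n$ of dimension at most $m$ is a family of charts whose images have union $X$. Write $\cN_r(X)$ for the least size of such a family.

For $1\le m<n$, let $\cN_K(m,n,d,r)$ be the maximum of $\cN_r(X(\cO))$ over all reduced $X\subset\AA^n_K$ of pure dimension $m$ and degree at most $d$, where $X(\cO)=X(K)\cap\cO^n$. Our main result is Theorem \ref{sharp}:

\begin{thmblock}
There are constants $c,C>0$, depending only on $n$, such that for every $K$, every $d>m$ and every sufficiently large $r$,
$$
c\,d^{m+1}r^m\le\cN_K(m,n,d,r)\le C\,d^{m+1}r^m .
$$
\end{thmblock}

The next statement holds for all $r$ and is uniform in $p$. It is the case $K=\QQ_p$ of Theorem \ref{poly}. The complexity of a semialgebraic set is the sum of the degrees of the polynomials in a quantifier-free description.

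\begin{thmblock}
There is $c=c(n)$ such that, for every prime $p$ and every semialgebraic $X\subset\ZZ_p^n$ of dimension at most $m$ and complexity at most $d$, with $d\geq2$, one has $\cN_r(X)\le d^{c}r^m$ for all $r$.
\end{thmblock}

The charts in these two results are locally analytic, but we do not claim that they are definable. If one does not follow the degree, definability can be kept. This is Theorem \ref{suban}:

\begin{thmblock}
Let $(X_y)_{y\in Y}$ be a subanalytic family of $m$-dimensional subsets of $\cO^n$. There is $C$ such that, for every $r$, the sets $X_y$ have $T_r$-parametrizations by at most $Cr^m$ charts, forming subanalytic families.
\end{thmblock}

By Proposition \ref{lower}, the factor $r^m$ is optimal in both statements.

\subsection{}
The exponent $m+1$ arises as follows. When $X$ degenerates, $X(\cO)$ breaks into polydiscs indexed by the lattice points of finitely many polytopes, and the coefficient of $r^m$ is a weighted volume of these polytopes. We have no good bound on their number. However, the minimal model program sorts them into two kinds. Those of the first kind can be filled by larger discs and cost $o(r^m)$ charts. Those of the second kind are all detected by one bicanonical form. From this form we build $m$ functions of degree $O(d)$, and B\'ezout's Theorem bounds the volume.

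One would like to have $\cN_K(m,n,d,r)\le Cd^{m+1}r^m$ for all $r$ and over all local fields. We prove this bound for geometrically integral curves in Theorem \ref{curves}. For $m\geq2$ we do not prove it: our threshold for $r$ depends on $K$, $n$ and $d$ and is not effective, and we need characteristic zero.

\subsection{Possible shortcuts}
Section \ref{sec:glue} is used throughout. The parametrizations of \cite{CCL} are needed only for Theorem \ref{suban}, and only with $r=1$. All the higher-dimensional birational geometry, apart from toroidalization, is contained in Proposition \ref{dich}, whose proof may be skipped on a first reading.

\section{Gluing analytic boxes with Taylor approximation}\label{sec:glue}

The domain of a chart may be any open set, so one chart can carry many polydiscs. In this section we give conditions under which it does. The idea of rescaling each ball separately, in place of a power map, is used for curves in \cite{Ver}.

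\subsection{}
Let $K$ be a non-archimedean local field, with valuation ring $\cO$, maximal ideal $\cM=\varpi\cO$ and residue field of cardinality $q$. We normalize $\ord\varpi=1$ and $|\varpi|=q^{-1}$, and write $\mu$ for the group of $(q-1)$-th roots of unity. The characteristic of $K$ is zero, except in Sections \ref{ssec:glue}, \ref{ssec:graded}, \ref{ssec:lower} and \ref{ssec:curves}, where it is arbitrary. In positive characteristic, charts are taken to be locally analytic, so that their Taylor coefficients are defined.

Let $\DD$ be the open unit disc of $\CC_p$. If $f$ is analytic and has no zero on $\DD^m$, then $f/f(0)$ has integral coefficients, and hence
\begin{equation}\label{unit}
|f(z)-f(0)|<|f(0)|\quad\text{for all }z\in\DD^m.
\end{equation}
A chart in fewer than $m$ variables becomes a chart in $m$ variables by composition with a projection.

\subsection{}\label{ssec:glue}
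A \emph{ball of level} $k\geq0$ is a set $a+\varpi^k\cM\subset\cO$, for which we fix a center $a$. A \emph{box} $B=\prod_iB_i$ is a product of $m$ balls $B_i=a_i+\varpi^{k_i}\cM$. Its normalized coordinates $z\in\cM^m$ are given by $u_i=a_i+\varpi^{k_i}z_i$. The use of an intermediate point in the next proof is taken from \cite{CCL}.

\begin{lem}[Gluing]\label{glue}
Let $\cB$ be a set of boxes, each with $k_1\le\dots\le k_m$, and let $\phi_B\in\cO\llb z\rrb^n$ for $B\in\cB$. Assume the following.
\begin{enumerate}
\item For each $B$ and $i$, the reduction of $\phi_B$ modulo $\varpi^{rk_i}$ does not involve $z_i$.
\item If $B\ne B'$ and $i$ is the first index with $B_i\neq B'_i$, then $B_i\cap B'_i=\emptyset$ and $|\phi_B(z)-\phi_{B'}(z)|\le|a_i-a'_i|^r$ for all $z\in\cM^m$.
\end{enumerate}
Then the map $f$ given by $\phi_B$ in the normalized coordinates of each $B$ satisfies $T_r$.
\end{lem}

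\begin{proof}
The boxes are disjoint, so $f$ is well defined. Fix $u\in B$ and write $f(u+h)=\sum c_\alpha h^\alpha$ on $B$. If $j$ is the last index with $\alpha_j>0$, then (1) gives $|c_\alpha|\le q^{-rk_j}\prod_lq^{k_l\alpha_l}$. Hence
\begin{equation}\label{coef}
|c_\alpha|\le q^{-(r-|\alpha|)k_j}\le1\quad\text{for }0<|\alpha|\le r.
\end{equation}
If $u+h\in B$, then $q^{k_l}|h_l|\le\min(1,q^{k_j}|h|)$ for $l\le j$, so $|c_\alpha h^\alpha|\le|h|^r$ for $|\alpha|\geq r$. Thus $f$ satisfies $T_r$ on $B$.

Now let $u'\in B'\neq B$ and let $i$ be as in (2). Put $T=T^{<r}_{u,f}$ and $\delta=|u-u'|$, so that $\delta\geq|a_i-a_i'|\geq q^{-k_i}$. Let $u''\in B$ have the same normalized coordinates as $u'\in B'$. Then $u''_j=u'_j$ for $j<i$, and $|u''-u|\le\delta$. By (2) and the first case, $f(u')-f(u'')$ and $f(u'')-T(u'')$ have norm at most $\delta^r$. The difference $T(u'')-T(u')$ involves only those $\alpha$ with $\alpha_j>0$ for some $j\geq i$. For these, $|c_\alpha|\le\delta^{r-|\alpha|}$ by (\ref{coef}). So this difference also has norm at most $\delta^r$.
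\end{proof}

Note that both conditions hold automatically when all the levels are $0$.

\subsection{Graded families}\label{ssec:graded}

\begin{defn}\label{graded}
Let $\theta\geq1$ be an integer. Consider series $\phi_{\tau,\xi}\in\cO\llb z_1,\dots,z_m\rrb^n$ indexed by some set of pairs $(\tau,\xi)\in\NN^m\times\mu^m$ with $\tau_1\le\dots\le\tau_m$. This family is \emph{$\theta$-graded} if the following hold for all $i$ and all $k\geq1$.
\begin{enumerate}
\item If $\tau_i\geq\theta k$, then $\phi_{\tau,\xi}$ modulo $\varpi^k$ does not involve $z_i,\dots,z_m$.
\item If $(\tau_j,\xi_j)=(\tau'_j,\xi'_j)$ for $j<i$ and $\tau_i,\tau'_i\geq\theta k$, then $\phi_{\tau,\xi}\equiv\phi_{\tau',\xi'}$ modulo $\varpi^k$.
\end{enumerate}
Its \emph{image} is the union of the sets $\phi_{\tau,\xi}(\cM^m)$.
\end{defn}

\begin{prop}\label{pack}
Let $A$ be the image of a $\theta$-graded family. Then $\cN_r(A)\le(\theta r)^m$. If $j\geq0$ is an integer and all the indices satisfy $\tau_m\geq2\theta rj$, then $\cN_r(A)\le(2\theta r)^{m-1}\lceil2\theta r/q^j\rceil$.
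\end{prop}

\begin{proof}
Write $\tau_i=\theta rk_i+s_i$ with $0\le s_i<\theta r$. For fixed $s$, attach to $(\tau,\xi)$ the box $\prod_i\varpi^{k_i}(\xi_i+\cM)$. If two such boxes first differ in the $i$-th factor, then $|a_i-a'_i|=q^{-\min(k_i,k'_i)}$. So Lemma \ref{glue} gives one chart for each $s$.

For the second bound, write $\tau_i=2\theta rk_i+s_i$ with $0\le s_i<2\theta r$, so that $k_m\geq j$. Fix $s_1,\dots,s_{m-1}$ and at most $q^j$ values of $s_m$. Label these values by elements $b\in\cM$ which are distinct modulo $\varpi^j\cM$. Use the same balls as before for $i<m$, and the ball $\varpi^{k_m}(\xi_m+b+\varpi^j\cM)$ for $i=m$. Its level is at most $2k_m$, and two distinct balls of this kind are at distance at least $q^{-2\min(k_m,k'_m)}$. So Lemma \ref{glue} applies again.
\end{proof}

Monomial maps give graded families. Let $\kappa_1,\dots,\kappa_N\in K^\times$, and let $\beta_1,\dots,\beta_N\in\ZZ^m$ span $\QQ^m$. For $v\in\RR^m$ put
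$$
\ell_i(v)=\ord\kappa_i+\langle\beta_i,v\rangle,
$$
which is the order of $\kappa_iu^{\beta_i}$ when $\ord u=v$. The \emph{type} of $v$ is the sequence $(i_1,\dots,i_m)$, where $i_k$ is the least index minimizing $\ell_i(v)$ among those $i$ for which $\beta_i$ is not in the span of $\beta_{i_1},\dots,\beta_{i_{k-1}}$. Put $\tau_k(v)=\ell_{i_k}(v)$. These numbers are nondecreasing in $k$.

A \emph{unimodular change} is a monomial change of the variables $u$ with matrix in $\mathrm{GL}_m(\ZZ)$. For a given type, such a change arranges that $\beta_{i_1},\dots,\beta_{i_k}$ span $\QQ^k\times0$ for every $k$.

\begin{lem}\label{mono}
Fix a type and make this change. Let $e\geq0$ and $\Phi\in\cO\llb x_1,\dots,x_N\rrb^n$. Substitute
$$
x_i=\kappa_iu^{\beta_i},\qquad u_j=\varpi^{v_j}\xi_j(1+\varpi^ez_j)
$$
in $\Phi$, where $\xi\in\mu^m$ and $v\in\ZZ^m$ has the given type, with all $\ell_i(v)>0$. The resulting series, indexed by $(\tau(v),\xi)$, form a $1$-graded family. If $\Phi$ is polynomial, it is enough that all $\ell_i(v)\geq0$.
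\end{lem}

\begin{proof}
For each $k$, the numbers $\tau_1,\dots,\tau_k$ determine $v_1,\dots,v_k$. If $\beta_i\in\QQ^{k-1}\times0$, then $x_i$ depends only on the first $k-1$ entries of $\tau$, $\xi$ and $z$. Otherwise $x_i$ is divisible by $\varpi^{\tau_k}$ in $\cO\llb z\rrb$.
\end{proof}

\subsection{Definable families}
Here definable means either semialgebraic or subanalytic.

\begin{thm}\label{suban}
Let $(X_y)_{y\in Y}$ be a definable family of $m$-dimensional subsets of $\cO^n$. There is $C$ such that, for every $r$, at most $Cr^m$ definable families of charts give a $T_r$-parametrization of every $X_y$.
\end{thm}

\begin{proof}
We use \cite[Theorem 3.2.6 and Proposition 3.2.7]{CCL} with $r=1$. After splitting the cells according to angular components and multiplying the variables by units, these results give the following. There are $e\geq0$ and finitely many definable families of $1$-Lipschitz maps $g_y:P_y\to X_y$ whose images cover $X_y$. Each $P_y$ is a union of boxes $\prod_i\varpi^{v_i}(1+\varpi^e\cM)$. On each box, $g_y$ is given by a power series which converges, is bounded by $1$ and is $1$-Lipschitz on $\prod_i\varpi^{v_i}(1+\varpi^e\DD)$. So, in normalized coordinates, this series has integral coefficients, and those of the terms involving $z_i$ are divisible by $\varpi^{v_i}$.

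Take $r'\in\{r,r+1\}$ prime to $p$, and define maps $\psi_s$ in one variable by
\begin{align*}
\psi_s(u)&=\varpi^s(1+\varpi^eu)\ \text{ on }\cM, &&\text{for }0\le s<re,\\
\psi_s(u)&=\varpi^su^{r'}\ \text{ on }\textstyle\bigcup_{k\geq0}\varpi^k(1+\varpi^e\cM), &&\text{for }re\le s<re+r'.
\end{align*}
Each of the displayed balls, of level $l$ say, is mapped onto a ball $\varpi^v(1+\varpi^e\cM)$ with $v\geq rl$, and every $v\geq0$ occurs. In normalized coordinates the map is given by an element of $z\cO[z]$.

Compose $g_y$ with $\psi_{s_1}\times\dots\times\psi_{s_m}$, and split the domain into $m!$ parts according to the ordering of the levels. After permuting the variables, condition (1) of Lemma \ref{glue} holds on each part. In condition (2), the two arguments of $g_y$ have the same first $i-1$ coordinates, and all their other coordinates have norm at most $|a_i-a_i'|^r$. So (2) holds because $g_y$ is $1$-Lipschitz. Each family $g_y$ thus gives at most $m!\,(re+r+1)^m$ families of charts.
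\end{proof}

\section{A $p$-adic analogue of the Binyamini-Novikov Theorem}\label{sec:poly}

\subsection{}
Say that $X\subset\cO^n$ has \emph{complexity at most $d$} if there are polynomials $f_j$ with $\sum\deg f_j\le d$ such that $X$ is a finite Boolean combination of sets $\{x\in\cO^n\mid f_j(x)\in a(K^\times)^k\}$, with $a\in K$ and $k\geq1$. By quantifier elimination, every semialgebraic subset of $\cO^n$ has this form.

\begin{thm}\label{poly}
There is $c=c(n)$ with the following property. Let $K$ be a finite extension of $\QQ_p$, let $d\geq2$, and let $X\subset\cO^n$ have dimension at most $m$ and complexity at most $d$. Then, for every $r$,
$$
\cN_r(X)\le d^{\,c[K:\QQ_p]}\,r^m.
$$
\end{thm}

The proof has two steps. We first find polynomially many polynomial maps whose local inverses extend to large polydiscs. We then sort these inverses into graded families, using only that they are bounded roots of one equation. In this section the constants in $O(1)$ depend only on the number of variables.

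\subsection{Analytic inverses}
For an integer $D\geq1$ put $\omega_D=|p|^{3\lfloor\log_pD\rfloor}$. Then $D^{-3[K:\QQ_p]}\le\omega_D\le1$, and $|k!|\geq\omega_D^k$ for $k\le D$.

We use a theorem of Dwork and Robba \cite{DR} and of Dwork and van der Poorten \cite{DP}; see \cite[Theorem 4.4]{BB}. Let $R\in\CC_p[z,y]$ be monic of degree $D$ in $y$, with discriminant nonzero on $|z|<s$. Then every power series root of $R$ converges on $|z|<s$ if $D<p$, and on $|z|<|p|^{\log_pD+1/(p-1)}s$ otherwise. In both cases it converges on $|z|<\omega_Ds$.

\begin{lem}\label{dwork}
Let $R(z,y)$ be monic of degree at most $D$ in $y$, with coefficients analytic on $\DD^m$ and with nowhere vanishing discriminant. Then its roots are given by analytic functions on the polydisc $|z|<\omega_D$.
\end{lem}

\begin{proof}
The roots at $0$ are simple, so they extend to formal series. Fix such a series $y(z)$ and $s<1$. Let $R_k$ be obtained by truncating the coefficients of $R$ at degree $k$. For large $k$ its discriminant has no zero on $|z|\le s$, and its roots there are bounded independently of $k$. It has a formal root agreeing with $y$ up to degree $k$. On each line through $0$ this root converges for $|z|<\omega_Ds$. The Cauchy inequalities on all these lines bound the homogeneous parts of $y$, and show that $y$ converges for $|z|<\omega_Ds$.
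\end{proof}

For $\lambda\in(K^\times)^m$ and $\rho\le1$, put
$$
B(\lambda,\rho)=\{x\in\CC_p^m\mid|x_i-\lambda_i|<\rho|\lambda_i|\text{ for all }i\}.
$$
The next proof uses successive derivatives, as in Denef's cell decomposition \cite{Den86}. We take one of the derivatives as a new coordinate.

\begin{prop}\label{box}
Let $0\neq F\in K[x_1,\dots,x_m]$ have degree at most $d$, with $d\geq2$. There are a polynomial $E\neq0$, a set $\cG$ of polynomial maps $\AA^m_K\to\AA^m_K$ and $\rho=q^{-e}\le1$ with the following properties.
\begin{enumerate}
\item The size of $\cG$, the degrees of its members and the degree of $E$ are at most $d^{O(1)}$, and $q^e\le d^{O(1)[K:\QQ_p]}$.
\item If $a\in K^m$ and $E(a)\ne0$, there are $g\in\cG$ with $\lambda=g(a)\in(K^\times)^m$ and an analytic map $\psi:B(\lambda,\rho)\to\CC_p^m$ such that $\psi(\lambda)=a$, $g\circ\psi$ is the identity, and $F\circ\psi$ has no zero.
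\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $m$, starting from the empty case $m=0$. Write $x=(x',y)$. Replacing $F$ by $yF$, assume that $l=\deg_yF\geq1$. Put $F_j=\partial_y^jF$, and let $G$ be the squarefree part of $F_0F_1\cdots F_l$. Apply the induction hypothesis to the product of the leading coefficient and the discriminant of $G$ with respect to $y$. This gives $E'$, $\cG'$ and $\rho'$. Put $E=E'G$, and let $\cG$ consist of the maps $(g',F_j)$ with $g'\in\cG'$ and $j<l$.

Let $E(a)\neq0$, and let $g'$, $\lambda'$, $\psi'$ correspond to $a'$. Multiply $\rho'$ by $\omega_{\deg G}$ and identify $B(\lambda',\rho')$ affinely with $\DD^{m-1}$, with $\lambda'$ at the origin. By Lemma \ref{dwork}, the roots $y_i(z)$ of $G(\psi'(z),y)$ are analytic, and their differences have no zero. Number them so that $\delta=|a_m-y_1(0)|$ is minimal, and define on $\DD^m$
$$
\Psi(z,w)=\bigl(\psi'(z),\ y_1(z)+(a_m-y_1(0))(1+w)\bigr).
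$$
By (\ref{unit}), the function $\Psi_m-y_i$ differs from its value $a_m-y_i(0)$ at the origin by less than $\max(|y_1(0)-y_i(0)|,\delta)\le|a_m-y_i(0)|$. Hence $G\circ\Psi$ has no zero, and neither has any $F_j\circ\Psi$.

The number $y_1(0)$ is a root of some $F_i(a',y)$. By Taylor's formula, $|F_{i+k}(a)|\delta^k\geq|k!\,F_i(a)|$ for some $k\geq1$. So there is $j<l$ with $\delta|F_{j+1}(a)|\geq\omega_l|F_j(a)|$. The series $h=F_j\circ\Psi/F_j(a)-1$ has integral coefficients, and $b=\partial_wh(0)$ satisfies $|b|\geq\omega_l$. The map
$$
(z,w)\longmapsto\bigl(z,\ b^{-2}h(b^2z,bw)\bigr)
$$
has integral coefficients and unipotent linear part, so it is an automorphism of $\DD^m$. Therefore $g=(g',F_j)$ has the required inverse, with $\rho=\omega_l^2\rho'$.
\end{proof}

\subsection{Roots in graded families}
Write $\|\cdot\|$ for the Gauss norm.

\begin{lem}\label{roots}
Let $R_{\tau,\xi}\in\cO\llb z\rrb[y]$ have degree at most $D$ and Gauss norm at least $q^{-e}$. Suppose that their tuples of coefficients form a $1$-graded family, and put $\theta=D(e+2)$. Then their roots in $\cO\llb z\rrb$ can be distributed among $D$ families, each of which is $\theta$-graded.
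\end{lem}

\begin{proof}
Adjoin $D+1$ further copies of the variables $z$. Let $\Omega$ be an algebraic closure of the fraction field of the resulting power series ring over $\cO$, with an extension of the Gauss norm. Let $R=R_{\tau,\xi}$ and $k\geq1$, and let $R'\equiv R$ modulo $\varpi^{\theta k}$. On a closed disc of radius $q^{-k}$ in $\cO_\Omega$, the supremum of $|R|$ is at least $q^{-Dk-e}>\|R-R'\|$. So $R$ and $R'$ have the same number of roots in every class modulo $\varpi^k$.

Choose total orders on the sets $\cO_\Omega/\varpi^k$ for which the projections are nondecreasing. They define a total order on $\cO_\Omega$. List the roots of each polynomial in $\cO_\Omega$ in this order, with multiplicities. Then the $j$-th roots of $R$ and $R'$ are congruent modulo $\varpi^k$. Let the $j$-th family consist of those $j$-th roots which lie in $\cO\llb z\rrb$. It satisfies condition (2) of Definition \ref{graded}.

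For condition (1), let $\tau_i\geq\theta k$ and let $\phi\in\cO\llb z\rrb$ be a root of $R$. Replacing $z_i,\dots,z_m$ by one of their $D+1$ copies does not change $R$ modulo $\varpi^{\theta k}$. So each of the $D+1$ corresponding copies of $\phi$ is congruent modulo $\varpi^k$ to a root of $R$. Two of them are therefore congruent to each other. This means that $\phi$ modulo $\varpi^k$ does not involve $z_i,\dots,z_m$.
\end{proof}

\begin{prop}\label{generic}
Let $V\subset\AA^n_K$ be integral, of dimension $m\geq1$ and degree at most $d$, with $d\geq2$. There is a closed subset $V'\subsetneq V$ of degree at most $d^{O(1)}$, containing the singular locus, such that $V(\cO)\setminus V'$ is covered by $d^{O(1)[K:\QQ_p]}r^m$ charts with values in $V(\cO)$.
\end{prop}

\begin{proof}
Take a general linear projection $\pi:V\to\AA^m_K$ and a general linear form $y$. Then $\pi$ is finite, and $y$ generates the function field of $V$ over that of $\AA^m_K$. Let $F$ be the product of the discriminant of $y$ and of the norms of those coordinates $x_j$ which are not identically zero on $V$. Its degree is at most $d^2+nd$. Over $F\neq0$, the variety $V$ is the \'etale cover defined by the minimal polynomial of $y$. Apply Proposition \ref{box} to $F$, and let $V'$ be the zero set of $(EF)\circ\pi$.

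Multiply $\rho$ by $\omega_d$, and still write $\rho=q^{-e}$. Let $x\in V(\cO)\setminus V'$. By Lemma \ref{dwork}, there are $g\in\cG$ and an analytic section
$$
\phi:B(\lambda,\rho)\to V,\qquad\phi(\lambda)=x,
$$
of $g\circ\pi$. It has coefficients in $K$, being the local inverse of $g\circ\pi$. Each component of $\phi$ is zero or has no zero, so it is bounded by $1$ by (\ref{unit}).

Fix $g$. The image of $(g\circ\pi,x_j):V\to\AA^{m+1}_K$ lies in a hypersurface of degree at most $d^{O(1)}$. So there is a nonzero $R\in K[\lambda,y]$, of degree at most $D=d^{O(1)}$, of which all components of all the sections $\phi$ are roots. Write
$$
R=\sum_\alpha\kappa_\alpha\lambda^\alpha R_\alpha(y),\qquad\kappa_\alpha\in K^\times,\quad\|R_\alpha\|=1.
$$
After multiplying $R$ by $1+\sum\lambda_i$, the differences of the exponents $\alpha$ span $\QQ^m$.

We sort the points $x$ by the following data. First fix an exponent $\alpha_0$ maximizing $|\kappa_\alpha\lambda^\alpha|$. Next fix the type of $\ord\lambda$ with respect to the monomials $(\kappa_\alpha/\kappa_{\alpha_0})\lambda^{\alpha-\alpha_0}$. In the variables $u$ adapted to this type, $B(\lambda,\rho)$ is given by
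$$
u_j=\eta_j\varpi^{v_j}\xi_j(1+\varpi^ez_j),\qquad z\in\DD^m,
$$
with $\xi_j\in\mu$ and with $\eta_j$ in a set of representatives of $(1+\cM)/(1+\varpi^e\cM)$. Finally fix $\eta$. There are at most $(D+1)^{m(m+1)}q^{em}$ choices in all.

By Lemma \ref{mono}, with $\eta$ absorbed into the constants, the coefficients of $R/(\kappa_{\alpha_0}\lambda^{\alpha_0})$ in $y$ now form a $1$-graded family of series in $z$. The Gauss norms of these polynomials are at least $\rho^D$, since $R$ has degree at most $D$ in $\lambda$. By Lemma \ref{roots}, applied to each of the $n$ components, the sections $\phi$ fall into $D^n$ families which are $\theta$-graded, with $\theta=D(De+2)$. Proposition \ref{pack} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}]
We bound $\cN_r(X\cap V)$, for integral $V$ of degree at most $d^{O(1)}$, by induction on $\dim V$. Dimension zero is clear, and $V=\AA^n_K$ gives the theorem. Take $V'$ from Proposition \ref{generic}, and add to it the zero sets of those $f_j$ which do not vanish identically on $V$. Then $X\cap V\setminus V'$ is open in the manifold $V(K)\setminus V'$. If it is nonempty, then $\dim V\le m$, and we restrict the charts of Proposition \ref{generic} to its preimages. The components of $V'$ have smaller dimension and total degree at most $d^{O(1)}$, so the induction hypothesis applies to them.
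\end{proof}

\section{Discs and bicanonical forms}\label{sec:mmp}

\subsection{}
Let $Y$ be a smooth integral $K$-variety of dimension $N$, projective over an affine variety $S$. Let $\Phi:Y\to\PP^n$ be such that $Y\to\PP^n\times S$ is birational onto its image, and put $H=\Phi^*\cO(1)$. Let $D$ be a reduced strict normal crossings divisor which is the support of the divisor of a regular function $t$. A \emph{corner} is a $K$-point lying on $N$ components of $D$.

For a linear form $\chi:\ZZ^N\to\QQ$, call a Laurent series \emph{$\chi$-positive} if all its exponents $\alpha$ satisfy $\chi(\alpha)\geq0$.

\begin{prop}\label{dich}
There is a section $\sigma$ of $2(K_Y+D)+(2n+1)H$ with the following property. Let $x$ be a corner with $\Phi(x)\in\AA^n$ and $\sigma(x)=0$. Then there are local equations $x_1,\dots,x_N$ of the components of $D$ at $x$, and a linear form $\chi\ne0$, such that the components of $\Phi$ and all regular functions on $Y\setminus D$ have $\chi$-positive expansions at $x$.
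\end{prop}

The dichotomy is modeled on the collapse of dual complexes under the minimal model program \cite{dFKX}, and on the description of the essential skeleton in \cite{NX}. We need it in a form which gives coordinates in one case and a form of bounded degree in the other.

\subsection{}
We use the terminology of \cite{KM}. The three lemmas below are stated over $\CC$, into which we embed $K$.

\begin{lem}\label{nadel}
Let $V$ be projective over an affine variety and let $(V,B)$ be log canonical. Suppose that $B$ is the support of $\dv t$ for a regular function $t$, and that $(V,B-\epsilon\dv t)$ is klt for small $\epsilon>0$. Let the point $x$ be a log canonical center. If $L$ is an integral divisor, Cartier at $x$, and $A=L-K_V-B$ is $\QQ$-Cartier and ample, then $\cO(L)$ has a section which does not vanish at $x$.
\end{lem}

\begin{proof}
Let $G$ be $1/(2k)$ times a general member of $|kA|$ through $x$, with $k$ large and divisible. For small rational $\epsilon$, the pair given by $B'=B-\epsilon\dv t+G$ is klt away from $x$ and is not klt at $x$. Take a log resolution $\pi:V'\to V$ and put
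$$
\cF=\pi_*\cO\bigl(K_{V'}+\lceil\pi^*(L-K_V-B')\rceil\bigr)\subset\cO(L).
$$
Since $L-K_V-B'\sim_\QQ A/2$, Kawamata-Viehweg vanishing gives $H^1(V,\cF)=0$. The quotient $\cO(L)/\cF$ is supported exactly at $x$. So the global sections of $\cO(L)$ map onto its fiber at $x$.
\end{proof}

The next lemma is known in several forms; see \cite{FMM} and the references there. We recall the argument by residues, which is due to Koll\'ar.

\begin{lem}\label{index}
Let $(V',B')\to(V,B)$ be a projective crepant birational morphism, with $(V',B')$ dlt and $B'$ reduced. Let $x$ be a zero-dimensional stratum of $B'$, with image $y$. Then $2(K_V+B)$ is Cartier at $y$.
\end{lem}

\begin{proof}
Let $k$ be the index of $K_V+B$ at $y$, and shrink $V$ so that $k(K_V+B)$ has a generator. Adjoining a $k$-th root $\omega$ of this generator gives the index one cover, which has a single point over $y$. The normalized pull-back of the cover to $V'$ is \'etale over $x$. It has $k$ points over $x$, and the residues of $\omega$ there are the $k$-th roots of a nonzero number.

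Take a dlt modification of this pull-back which is an isomorphism over the strict normal crossings locus. The $k$ points are minimal log canonical centers in one connected fiber over the index one cover. By \cite[Theorem 4.40]{Kol} they are $\PP^1$-linked. That is, any two are joined by a chain of one-dimensional strata isomorphic to $\PP^1$, each passing through two consecutive zero-dimensional strata. On such a line the residue of $\omega$ has two simple poles and no other pole. Hence the $k$ residues agree up to sign, and $k\le2$.
\end{proof}

\begin{lem}\label{hodge}
Let $V$ be normal and quasi-projective, of dimension $N$, and let $B$ be a reduced divisor given by $x_1\cdots x_N=0$ in coordinates at a smooth point $x$. Let $U$ be the smooth locus of $V\setminus B$. Suppose that some regular $N$-form on $U$ is $\dlog x_1\wedge\dots\wedge\dlog x_N$ times a Laurent series with nonzero constant term. Then $\cO(K_V+B)$ has a section which does not vanish at $x$.
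\end{lem}

\begin{proof}
Choose a smooth compactification of $U$ with normal crossings boundary, which agrees with $V$ near $x$ and at the generic points of $B$. The iterated residue at $x$ is a morphism of mixed Hodge structures $H^N(U)\to\QQ(-N)$, and it is nonzero by hypothesis. Such morphisms are strict for the Hodge filtration, and $F^NH^N(U)$ is the space of logarithmic $N$-forms \cite{Del}. So some logarithmic $N$-form has nonzero residue at $x$. It is the required section.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dich}]
Let $W$ be the normalization of the image of $Y$ in $\PP^n\times S$. The pair $(Y,D-\epsilon\dv t)$ is klt, and its log canonical divisor is $\QQ$-linearly equivalent to $K_Y+D$. As $Y\to W$ is birational, the $(K_Y+D)$-minimal model program with scaling over $W$ terminates with a model $Y'$ on which this divisor is semiample over $W$; see \cite{BCHM}, and \cite{LM} for fields which are not algebraically closed. We run it over $K$, and keep the names $D$ and $H$ on all models. The models in the program are $\QQ$-factorial and dlt. Let $Y'\to Y^c$ be the crepant morphism to the model on which $K_{Y^c}+D$ is ample over $W$. Say that a corner \emph{survives} if it never lies in the exceptional locus of an extremal contraction of the program.

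\smallskip
\emph{Surviving corners.} We first show that $K_{Y^c}+D+(2n+1)H$ is ample over $S$. Consider, over $\CC$, a $(K_{Y^c}+D)$-negative extremal ray of $Y^c$ over $S$. No curve in this ray is contracted in $W$. So $H$ is positive on the ray, and the fibers of its contraction have dimension at most $n$. By \cite{Kaw}, the ray contains a curve on which $-(K_{Y^c}+D)$ has degree at most twice the largest fiber dimension, hence at most $2n$. By the cone theorem $K_{Y^c}+D+2nH$ is nef. Adding a large multiple of $H$ makes it ample, so adding $H$ does too.

The image in $Y^c$ of a surviving corner is a log canonical center. By Lemmas \ref{index} and \ref{nadel}, some section of $2(K_{Y^c}+D)+(2n+1)H$ does not vanish there. The spaces of sections on $Y$, $Y'$ and $Y^c$ are the same, and they commute with extension of the ground field. So a general section $\sigma$ over $K$ vanishes at none of the finitely many surviving corners.

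\smallskip
\emph{Other corners.} Let $x$ be a corner with $\Phi(x)\in\AA^n$ which does not survive. Consider the first contraction $V\to Z$ whose exceptional locus contains $x$, and a contracted curve $\Gamma$ through $x$. Shrink $Z$ to an affine neighborhood of the image of $x$ on which the components of $\Phi$ are regular. A divisor defined over $K$ is ample if it has positive degree on $\Gamma$, and $(K_V+D)\cdot\Gamma<0$. Let $D_1,\dots,D_N$ be the components through $x$, and put
$$
\chi(\alpha)=-\sum\alpha_iD_i\cdot\Gamma,\qquad R=\cO(V\setminus D).
$$
Some $D_i$ does not contain $\Gamma$, so $\chi\ne0$. If $\chi(\alpha)\geq0$, then Lemma \ref{nadel} with $L=-\sum\alpha_iD_i$ gives an element of $R$ which is $x^\alpha$ times a unit at $x$.

Order the exponents by total degree and then lexicographically. We claim that the least exponent $\alpha$ of any nonzero $f\in R$ satisfies $\chi(\alpha)\geq0$. Otherwise Lemma \ref{nadel} applies to $L=K_V+D+\sum\alpha_iD_i$. It gives a form $\omega$, regular on the smooth locus of $V\setminus D$, which is a unit times $x^{-\alpha}\dlog x_1\wedge\dots\wedge\dlog x_N$ at $x$. By Lemma \ref{hodge} for $f\omega$, some section of $K_V+D$ does not vanish at $x$. This is impossible, since $K_V+D$ has negative degree on a complete curve through $x$.

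Choose a basis $b_1,\dots,b_N$ of $\ZZ^N$ with $\chi(b_i)=0$ for $i<N$ and $\chi(b_N)>0$. After multiplying the $x_i$ by units, we may assume that all the $x^{b_i}$ lie in $R$. Suppose that $f\in R$ has an exponent $\alpha$ with $\chi(\alpha)<0$, and take the least one. The finitely many terms before it form a polynomial in $x^{\pm b_1},\dots,x^{\pm b_{N-1}},x^{b_N}$. Subtract this polynomial from $f$ and multiply by a large power of $x^{b_1+\dots+b_{N-1}}$. The result lies in $R$ and contradicts the claim. So all elements of $R$ are $\chi$-positive.
\end{proof}

\section{The exact order in the degree and the smoothness}\label{sec:sharp}

\subsection{}
Let $1\le m<n$, and recall the number $\cN_K(m,n,d,r)$ from Section \ref{ssec:intro}. It is finite by Theorem \ref{poly}.

\begin{thm}\label{sharp}
There are $c_m>0$ and $C_n$ such that, for every finite extension $K$ of $\QQ_p$,
$$
\limsup_{r\to\infty}\frac{\cN_K(m,n,d,r)}{r^m}\le C_n\,d^{m+1}\quad\text{for all }d\geq1,
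$$
and $\cN_K(m,n,d,r)\geq c_m\,d^{m+1}r^m$ for all $d>m$ and $r\geq4d$.
\end{thm}

We start with the lower bound. For the upper bound we reduce to finitely many polytopes, estimate the number of charts by a weighted volume, and then bound that volume.

\subsection{A lower bound}\label{ssec:lower}

\begin{prop}\label{lower}
Let $d>m$, $s=\lfloor d/(m+1)\rfloor$ and $r\geq4d$. There is a hypersurface $X\subset\AA_K^{m+1}$ of degree at most $d$ with
$$
\cN_r(X(\cO))\geq\frac{s^{m+1}r^m}{4^m\,m!}.
$$
\end{prop}

\begin{proof}
Choose $s$ distinct elements of $\cO$, at most $\lceil s/q^k\rceil$ of them in each class modulo $\varpi^k$ for every $k$. Let $Q$ be the monic polynomial with these roots, so that $\ord Q'(a)<s$ at each root $a$. Define $X$ by
$$
Q(x_0)Q(x_1)\cdots Q(x_m)=\varpi^{r-1}.
$$

Let $f$ be a chart with values in $X$, let $u$ be in its domain, and put $T=T^{<r}_{u,f}$. The polynomial $\prod_iQ(T_i(u+h))-\varpi^{r-1}$ has integral coefficients. It vanishes to order $r$ at $h=0$, because the domain is open. So no $T_i-a$ has a zero on the closed polydisc $|h|\le q^{-1}$ over the algebraic closure, and there its constant term strictly dominates its other terms. This constant term has norm at least $q^{1-r}$, whereas $|f-T|\le q^{-r}$ on the residue class of $u$. Hence the images $x,x'$ of two points in one residue class satisfy
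\begin{equation}\label{close}
|x_i-x'_i|<|x_i-a|\quad\text{for all }i\text{ and all roots }a.
\end{equation}

Choose roots $a_0,\dots,a_m$ and elements $c_i\in\varpi^{k_i}\mu$ with $k_i\geq2s$ and $\prod c_i=\varpi^{r-1}$. By Hensel's Lemma there is $x_i\in\cO$ with $Q(x_i)=c_i$, strictly closer to $a_i$ than to the other roots. This gives at least $s^{m+1}(q-1)^m(r-2d)^m/m!$ points of $X(\cO)$. No two of them satisfy (\ref{close}), which preserves both the nearest root and the class of $Q(x_i)$ modulo $1+\cM$. So a chart covers at most $q^m$ of them.
\end{proof}

\subsection{Reduction to polytopes}\label{ssec:red}
Take a sequence $(X_\nu,r_\nu)$ with $r_\nu\to\infty$ which realizes the upper limit, and a nonprincipal ultrafilter on the indices. We omit $\nu$. Assertions hold for almost all $\nu$, limits and the symbols $O$, $o$ are taken along the ultrafilter, and \emph{fixed} means independent of $\nu$. All charts take values in $X(\cO)$.

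By Theorem \ref{poly}, algebraic subsets of $X$ of bounded degree and dimension less than $m$ need $O(r^{m-1})$ charts, and we ignore them. We may treat the components of $X$ separately, since $\sum d_i^{m+1}\le(\sum d_i)^{m+1}$. The $K$-points of a component which is not geometrically integral are singular. So we assume that $X$ is geometrically integral of degree $d$.

The closures $\overline X\subset\PP^n$ are fibers of a fixed family $\cX\subset\PP^n\times S$, over $K$-points $s$ of a projective variety $S$. Taking $S$ minimal, we may assume that $S$ and $\cX$ are integral, and that $s$ lies outside each fixed proper closed subset of $S$.

We now apply weak toroidalization \cite[Theorem 1.1]{ADK}, which Denef \cite{Den13} also used to study $p$-adic points. After a projective birational modification of $S$, it gives a modification $Y$ of $\cX$ and a morphism $f:Y\to S$ of smooth varieties which is toroidal for strict normal crossings divisors $E\subset S$ and $D^+\supset f^{-1}(E)$. We use only that $f^*\Omega^1_S(\log E)$ is a subbundle of $\Omega^1_Y(\log D^+)$. Let $\Phi:Y\to\PP^n$ be the natural map. Then $Y_s$ is smooth, and $Y_s\to\overline X$ is an isomorphism away from a set that we ignore.

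Put $s_0=\lim s\in S(K)$, and let $t_1,\dots,t_b$ be equations of the components of $E$ at $s_0$. Among models with the subbundle property, choose one with $b$ minimal. Then
\begin{equation}\label{indep}
\ord t^\gamma(s)\text{ is unbounded for every nonzero }\gamma\in\ZZ^b.
\end{equation}
Indeed, suppose that it is bounded. Blow up strata of $E$ until $t^\gamma$ or $t^{-\gamma}$ is regular at each point over $s_0$, and then strata of $D^+$ until $f$ lifts. This preserves the logarithmic cotangent bundles. At the new limit point $t^\gamma$ is a unit. If $b$ components passed through that point, the $t_j$ would be units times monomials in their equations, with unimodular exponent matrix, and $t^\gamma$ would not be a unit. So $b$ has decreased, a contradiction.

Complete $t_1,\dots,t_b$ to a system of coordinates $(t_j)$ vanishing at $s_0$, and shrink $S$ to a small affine neighborhood. Let $D\subset Y$ be the support of the divisor of $\prod t_j$. By the subbundle property, the $t_j$ with $j>b$ have independent differentials on each stratum of $D^+$. So $D$ has strict normal crossings. Take $\sigma$ from Proposition \ref{dich}, and call a corner \emph{essential} if $\sigma$ does not vanish there.

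Let $x\in Y(K)$ satisfy $f(x)=s_0$ and $\Phi(x)\in\cO^n$. Take coordinates $x_1,\dots,x_N$ adapted to $D$, and write $t_j=c_jx^{a_j}U_j$ with $c_j\in K^\times$ and $U_j(0)=1$. If the vectors $a_j$ are linearly dependent, then so are $a_1,\dots,a_b$. In that case a neighborhood of $x$ misses $Y_s(K)$ by (\ref{indep}), and we discard it. Assume now that they are independent.

If $x$ is not an essential corner, we may assume that there is $\chi\neq0$ such that $\Phi$ and the $t_j^{\pm1}$ are $\chi$-positive. For a corner this is Proposition \ref{dich}. Otherwise take $\chi(\alpha)=\alpha_N$, where $x_N=0$ is not a component of $D$. It follows that $\chi(a_j)=0$ and that the $U_j$ are $\chi$-positive.

In all cases, multiplying the $x_i$ by products of rational powers of the $U_j$ gives analytic coordinates in which $t_j=c_jx^{a_j}$. This preserves $\chi$-positivity, since the multipliers are $\chi$-positive. After scaling, the coordinates identify $\DD^N$ with a neighborhood of $x$ in $Y(\CC_p)$, and $\Phi\in\cO\llb x\rrb^n$. At an essential corner we also arrange that $\sigma$ is a constant times a unit of $\cO\llb x\rrb$ times $(\dlog x_1\wedge\dots\wedge\dlog x_N)^{2}$. Here $H$ is trivialized over $\AA^n$ as usual. We take the neighborhoods of distinct essential corners to be disjoint. By compactness, finitely many fixed neighborhoods cover $Y_s(K)\cap\Phi^{-1}(\cO^n)$, and we may ignore the points where some $x_i$ vanishes.

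In the torus with coordinates $x$, the equations $c_jx^{a_j}=t_j(s)$ define a bounded number of disjoint cosets of a split subtorus of dimension $m$. A coset with a $K$-point is parametrized isomorphically by $x_i=\kappa_iu^{\beta_i}$. Here $\beta_i$ is the image of the $i$-th basis vector in the largest torsion-free quotient $\ZZ^m$ of $\ZZ^N/\sum\ZZ a_j$. This is the situation of Section \ref{ssec:graded}. A \emph{window} is a choice of a neighborhood, a coset and a type. There are boundedly many windows. We call a window essential if its neighborhood is that of an essential corner.

Fix $\epsilon>0$. By Lemma \ref{mono} with $e=0$ and the second bound of Proposition \ref{pack}, there is a fixed $J$ such that the points with $\tau_m\geq Jr$, in all windows together, are covered by $\epsilon r^m$ charts.

For $\Delta\subset\RR^m$ put $\TT(\Delta)=\{u\in(\CC_p^\times)^m\mid\ord u\in\Delta\}$. In a given window, let $\Delta$ be the set of real $v$ of the given type with all $\ell_i(v)>0$ and $\tau_m(v)<Jr$. It remains to cover the image of the $K$-points of $\TT(\Delta)$ under the Laurent series
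$$
\phi(u)=\Phi(\kappa_1u^{\beta_1},\dots,\kappa_Nu^{\beta_N}),
$$
all of whose terms are bounded by $1$ on $\TT(\Delta)$.

The set $\Delta$ has diameter $O(r)$ and is defined by linear inequalities with fixed linear parts. We may assume that it contains a lattice point and, after scaling $u$, that this point is $0$. Then $r^{-1}\Delta$ tends to a compact polytope. Let $U$ be its interior, which may be empty. Every fixed compact $Q\subset U$ satisfies $rQ\subset\Delta$, and $\Delta$ has $(\vol U+o(1))r^m$ lattice points. Each lattice point $v$ needs at most one chart, namely $u\mapsto\phi(\varpi^vu)$ on $(\cO^\times)^m$.

\begin{lem}\label{iness}
A window which is not essential needs $O(r^{m-1})$ further charts.
\end{lem}

\begin{proof}
The form $\chi$ factors through $\ZZ^m$. So, after a unimodular change, $\phi$ involves only nonnegative powers of $u_m$. The lattice points of $\Delta$ lie on $O(r^{m-1})$ lines parallel to the last axis. On each line take the point $v$ with least $v_m$. Then $\phi(\varpi^vu)$ has integral coefficients and converges on $(\cO^\times)^{m-1}\times\cO$. It satisfies the equations of $X$ identically, it is a chart by Lemma \ref{glue}, and it accounts for the whole line.
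\end{proof}

\subsection{Two volume estimates}
Let $g=\sum c_\alpha u^\alpha$ be a Laurent series over $K$, depending on $\nu$. Suppose that its terms have order at least $-Cr$ on $\TT(rU')$, for a fixed $C$ and a fixed open set $U'$. The \emph{weight} of a term at $w\in U'$ is
$$
\lim r^{-1}\ord c_\alpha+\langle\alpha,w\rangle\in\RR\cup\{+\infty\}.
$$
Since $U'$ is open, $r^{-1}\ord c_\alpha+\langle\alpha,w\rangle$ tends to infinity with $\alpha$, uniformly in $\nu$ and locally uniformly in $w$. Let $\val_wg$ be the least weight. This is a limit of normalized Gauss valuations. Say that $g$ is \emph{monomial at $w$, with exponent $\alpha$}, if $\val_wg$ is finite and attained only at $\alpha$. Where $\val_wg$ is finite, this holds outside a locally finite union of hyperplanes. In that case $g=c_\alpha u^\alpha(1+h)$, where $\ord h\geq\eta r$ on $\TT(rU'')$ for a fixed $\eta>0$ and a fixed neighborhood $U''$ of $w$.

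A \emph{small change} multiplies the $u_i$ by fixed rational powers of such series $1+h$. On the Banach algebra of Laurent series bounded on $\TT(rU'')$ it acts as the identity plus an operator of norm less than $1$. So it is an analytic automorphism over $K$, and it preserves $\ord u$. It also preserves $\val_w$ and the exponents of monomial series. The same is true for the coefficient of an $m$-form with respect to $\dlog u=\dlog u_1\wedge\dots\wedge\dlog u_m$.

For $I\subset\{1,\dots,n\}$ write $d\phi_I=\bigwedge_{i\in I}d\phi_i$. For $w\in U$ put
$$
a(w)=\min_{\#I=m}\val_w\bigl(d\phi_I/\dlog u\bigr)\in[0,+\infty].
$$

\begin{lem}\label{cost}
The number of further charts needed for a window is at most
$$
r^m\sum_{j\geq0}q^{-j}\vol\{w\in U\mid a(w)\le m(j+1)\}+o(r^m).
$$
\end{lem}

\begin{proof}
Fix an integer $j\geq1$. We claim that near almost every $w$ with $a(w)>mj$, unimodular and small changes give coordinates in which all terms of $\phi$ involving $u_m$ have weight greater than $j$.

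Write $\ZZ^l$ for $\ZZ^l\times0$. Suppose that, on some open set, we have found $k-1$ components of $\phi$ of the form
\begin{equation}\label{triang}
\psi_l(u_1,\dots,u_{l-1})+c_lu^{\alpha_l},\qquad\alpha_l\in\ZZ^l\setminus\ZZ^{l-1},\quad l<k,
\end{equation}
where $c_lu^{\alpha_l}$ has weight less than $j$. If at $w$ all terms of $\phi$ with exponent outside $\ZZ^{k-1}$ have weight greater than $j$, the claim holds near $w$. At almost every other $w$ there is a component in which the sum of these terms is monomial, with $\val_w<j$. A unimodular change of $u_k,\dots,u_m$ puts its exponent in $\ZZ^k$, and a small change of $u_k$ turns it into a single term. This extends (\ref{triang}) to $l=k$ near $w$. If we reach $l=m$, the Jacobian matrix of these $m$ components is triangular, and $a(w)\le mj$. Countably many neighborhoods suffice at each step, so the claim follows.

Let $Q$ be a fixed compact cube on which such coordinates exist. For lattice points $v\in rQ$ and $\xi\in\mu^m$, the series $\phi(\varpi^v\xi(1+z))$ has integral coefficients. Modulo $\varpi^{jr}$ it is independent of $v_m$, $\xi_m$ and $z_m$. Take up to $q^j$ lattice points with the same $v_1,\dots,v_{m-1}$, and attach to $(v,\xi)$ the box
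$$
\prod_{i<m}(\xi_i+\cM)\times(c+\varpi^j\cM),
$$
with a different last factor for each pair $(v_m,\xi_m)$. By Lemma \ref{glue} these series form one chart. So $Q$ needs at most $q^{-j}\vol(Q)r^m+O(r^{m-1})$ charts.

Finally, cut $U$ by a fine grid of cubes. On each cube use the largest available $j$ below a large fixed bound, and use one chart per lattice point elsewhere. Let the mesh tend to $0$ and then the bound tend to infinity. Almost every $w$ with $mj<a(w)\le m(j+1)$ is eventually counted with a factor at most $q^{-j}$, and almost every $w$ with $a(w)=+\infty$ with a factor tending to $0$. The lemma follows by dominated convergence.
\end{proof}

\begin{lem}\label{volume}
For every $T>0$, the sum of $\vol\{w\in U\mid a(w)\le T\}$ over all essential windows is at most $C'_n\,d^{m+1}T^m$, where $C'_n$ depends only on $n$.
\end{lem}

\begin{proof}
Divide $\sigma$ by the square of $\bigwedge_j\dlog t_j$ and restrict to $Y_s$. We get a bicanonical form $\sigma_s$ whose polar divisor is at most $2n+1$ times the pull-back of the hyperplane at infinity. In an essential window, $\sigma_s/(\dlog u)^2$ is monomial at each $w\in U$, with exponent $0$ and $\val_w=0$. Indeed, $\kappa_iu^{\beta_i}$ has positive weight on $U$ whenever $\beta_i\neq0$.

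For a sequence $\mathbf I=(I_1,\dots,I_m)$ of subsets of $\{1,\dots,n\}$ with $\#I_k=m-k+1$, define rational functions on $X$, as long as they are nonzero, by
$$
g_k=\bigl(\dlog g_1\wedge\dots\wedge\dlog g_{k-1}\wedge d\Phi_{I_k}\bigr)^{2}\big/\sigma_s .
$$

\emph{Step 1. If $g=(g_1,\dots,g_m)$ is generically finite, its degree is $O_n(d^{m+1})$.}
Take general linear forms $z_1,\dots,z_m,y$. They map $X$ birationally to a hypersurface $F(z,y)=0$ of degree $d$, monic in $y$, and $z$ gives a finite map from the normalization of $\overline X$ to $\PP^m$. Let $H_\infty$ be the divisor at infinity on the normalization, and put $F_y=\partial F/\partial y$. If a function $P$ has $\dv P\geq-hH_\infty$, then Lagrange interpolation in $y$ shows that $PF_y$ is a polynomial in $(z,y)$ of degree less than $h+d$. This applies to the $\Phi_i$, with $h=1$.

The different divides $F_y$, so $\omega=dz_1\wedge\dots\wedge dz_m/F_y$ satisfies $\dv\omega\le(d-m-2)H_\infty$. Hence the remark also applies to $P=\sigma_s/\omega^2$, with $h=2d+2n+1$. On $X$, differentiation in $z_i$ is the operator $\partial_{z_i}-(F_{z_i}/F_y)\partial_y$. Each $g_k$ is obtained from $P$, $F_y$ and the $\Phi_i$ by $O_n(1)$ differentiations and field operations. So it is a quotient of polynomials in $(z,y)$ of degree $O_n(d)$. B\'ezout's Theorem now gives the bound.

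\smallskip
\emph{Step 2. For almost every $w$ with $a(w)<\infty$ there is $\mathbf I$ such that the $g_k$ are monomial at $w$, have linearly independent exponents, and satisfy $0\le\val_wg_k\le2a(w)$.}
Let $I_1$ realize the minimum $a(w)$. Suppose that $g_1,\dots,g_{k-1}$ have been found, where $k\geq1$. After a unimodular change and a small change near $w$, they are constants times monomials in $u_1,\dots,u_{k-1}$. Then $g_k$ is the square of
$$
M_{I_k}=\det\bigl(u_i\,\partial\phi_l/\partial u_i\bigr)_{i\geq k,\ l\in I_k}
$$
times a monomial series with exponent $0$ and $\val_w=0$. All the series $u_i\partial\phi_l/\partial u_i$ have $\val_w\geq0$. So the Laplace expansion of $d\phi_{I_1}/\dlog u$ along the rows $i<k$ gives a set $I_k$ with $0\le\val_wM_{I_k}\le a(w)$.

Expand $M_{I_k}$ by multilinearity in the terms of the $\phi_l$. A contribution with exponent in $\ZZ^{k-1}$ is a multiple of the determinant of $m-k+1$ vectors of $\ZZ^{m-k+1}$ whose sum is zero, so it vanishes. Hence, for almost every $w$, the series $g_k$ is monomial with exponent outside $\ZZ^{k-1}$. This proves Step 2.

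\smallskip
\emph{Step 3.} Fix $\mathbf I$. In the disjoint union of the sets $U$ of the essential windows, let $A$ be the open set where the $g_k$ are monomial with independent exponents. The map $A\to\RR^m$ given by $w\mapsto(\val_wg_k)_k$ is locally affine, and its determinant is a nonzero integer.

Take finitely many points of $A$ with the same image $\gamma$. Near each of them a small change makes $g$ a monomial map with invertible exponent matrix. So, over a small neighborhood of each point, $g$ takes any given value $\lambda\in(\CC_p^\times)^m$ with $\lim r^{-1}\ord\lambda=\gamma$. The points of $Y_s(\CC_p)$ obtained in this way are distinct, because the neighborhoods of essential corners, the cosets and the types are disjoint. We may take $\lambda$ outside any proper closed subset. By Step 1, the fibers of $A\to\RR^m$ therefore have $O_n(d^{m+1})$ points. So the preimage of $[0,2T]^m$ has volume $O_n(d^{m+1}T^m)$. Summing over $\mathbf I$ and using Step 2 proves the lemma.
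\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The lower bound is Proposition \ref{lower}. For the sequence of Section \ref{ssec:red}, Lemmas \ref{iness}, \ref{cost} and \ref{volume} give
$$
\lim\frac{\cN_r(X(\cO))}{r^m}\le\epsilon+C'_n\,d^{m+1}\sum_{j\geq0}2^{-j}\bigl(m(j+1)\bigr)^m.
$$
Since $\epsilon$ is arbitrary, the upper bound follows.
\end{proof}

\subsection{Curves in any characteristic}\label{ssec:curves}
In dimension one, regular models over $\cO$ replace Section \ref{sec:mmp}, and no condition on $r$ or $K$ remains. We count components in the manner of Artin and Winters \cite{AW}. For the standard facts on arithmetic surfaces, see \cite[Chapters 9 and 10]{Liu}.

\begin{thm}\label{curves}
There is an absolute constant $C$ with the following property. For every non-archimedean local field $K$, every geometrically integral curve $X\subset\AA^n_K$ of degree $d$ and every $r$, one has $\cN_r(X(\cO))\le Cd^2r$.
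\end{thm}

\begin{proof}
Let $\Phi:\cX\to\PP^n_\cO$ be the minimal desingularization of the closure of $X$. The arithmetic genus of $\overline X$ is at most $(d-1)(d-2)/2$. So all but at most $d^2$ points of $X(\cO)$ lift to $\cX(\cO)$, and $M=\omega_{\cX/\cO}+3\Phi^*\cO(1)$ has degree at most $d^2$ on the generic fiber. Let $\Gamma$ run over the components of the geometric special fiber, with multiplicities $m_\Gamma$. Then $\sum m_\Gamma M\cdot\Gamma\le d^2$. By minimality and adjunction $M\cdot\Gamma\geq0$, with equality only for smooth rational $(-2)$-curves contracted by $\Phi$. Call these curves \emph{null}.

If $\Gamma$ is not null, then $2p_a(\Gamma)-\Gamma^2\le3M\cdot\Gamma$, and $\Gamma$ meets at most $-m_\Gamma\Gamma^2$ other components. So the number of such $\Gamma$, their total genus, and the number of connected configurations of null curves are all $O(d^2)$. Each configuration is a Dynkin diagram, and so has at most three ends.

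A null curve of multiplicity one which is not an end has exactly two neighbors, both of multiplicity one. Its configuration is then a chain of curves of multiplicity one. If Frobenius does not fix each curve of such a chain, then at most one of them contains a smooth rational point of the special fiber. If it does, contract the curves other than the ends. This gives a node with complete local ring $\cO\llb x_1,x_2\rrb/(x_1x_2-\varpi^l)$, and $\Phi$ factors through the contraction. By Lemma \ref{mono} and Proposition \ref{pack}, the points of $X(\cO)$ reducing to this node are covered by $2r$ charts.

Every other point of $\cX(\cO)$ reduces to a smooth rational point on one of $O(d^2)$ curves of total genus $O(d^2)$. By the Weil bound there are $O(d^2q)$ such points. Each has complete local ring $\cO\llb z\rrb$. So those which map to $\AA^n$ give series in $\cO\llb z\rrb^n$, and by Lemma \ref{glue} any $q$ of these series form one chart.
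\end{proof}

By Proposition \ref{lower} this bound is optimal over every local field. Theorems \ref{sharp} and \ref{curves} leave the following open.

\begin{question}
For $m\geq2$, does $\cN_K(m,n,d,r)\le C_nd^{m+1}r^m$ hold for all $r\geq1$? Does it hold over local fields of positive characteristic?
\end{question}

\end{document}
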